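\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\conn}{\leftrightarrow}

\begin{document}

\title{Factorization of Variance and Entropy for the XY Model\\ up to Criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
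\maketitle

\begin{abstract}
We prove rapid mixing of the Glauber dynamics for the XY (plane rotator) model throughout its disordered phase $\beta<\beta_c$. To our knowledge this was previously known only at sufficiently high temperature. The proof factorizes variance and entropy along separators, some of which are random and are found inside a bond representation of the model. For every $\beta<\beta_c$ we show that:
\begin{enumerate}
\item On rectangles of $\Z^2$ with $N$ sites and any boundary condition, entropy tensorizes with a constant multiplier and the mixing time is $O(N\log N)$. This tensorization fails for $\beta\ge\beta_c$, so its threshold is exactly the Berezinskii--Kosterlitz--Thouless point;
\item On the $N$-site torus in any dimension, variance tensorizes with multiplier $N^{o(1)}$ and the mixing time is at most $N^{2+o(1)}$;
\item In any dimension the influence of an arbitrary boundary condition decays exponentially, and the Gibbs measure is unique.
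\end{enumerate}
\end{abstract}

\section{Introduction}

The XY model is the simplest lattice spin system with a continuous symmetry. Let $d\ge2$ and let $\Lambda\subset\Z^d$ be finite. Write $\partial\Lambda$ for its outer vertex boundary and $E(\Lambda)$ for the edges with at least one endpoint in $\Lambda$. Each $x\in\Lambda$ carries a unit vector $S_x\in\mathbb{R}^2$. A \emph{boundary condition} $\tau$ fixes a vector $S_u=\tau_u$ of length at most one at each $u\in\partial\Lambda$; the choice $\tau\equiv0$ is called free. The Gibbs distribution at inverse temperature $\beta$ is
\[
\mu_\Lambda^\tau(dS)\propto\exp\Big(\beta\sum_{xy\in E(\Lambda)}S_x\cdot S_y\Big)\prod_{x\in\Lambda}dS_x,
\]
where $dS_x$ is the uniform distribution on the circle. Let $G(x)$ be the limit of $\E[S_0\cdot S_x]$ under free boundary conditions as $\Lambda\uparrow\Z^d$, and set
\[
\chi(\beta)=\sum_{x\in\Z^d}G(x),\qquad \beta_c=\sup\{\beta:\chi(\beta)<\infty\}.
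\]
For $d=2$ this is the Berezinskii--Kosterlitz--Thouless (BKT) point, which is finite by a theorem of Fr\"ohlich and Spencer \cite{FS81}.

A step of the \emph{Glauber dynamics} resamples the spin at a uniformly random site from its conditional law given all other spins. Its mixing time is the number of steps needed to come within $1/4$ of equilibrium in total variation from the worst start. We control it through \emph{approximate tensorization (AT)} of variance or entropy with multiplier $K$, meaning that for all $f$ (nonnegative in the second case)
\[
\Var f\le K\sum_x\E[\Var_xf]\qquad\text{or}\qquad \Ent f\le K\sum_x\E[\Ent_xf].
\]
Here $\Ent f=\E[f\log f]-\E f\log\E f$, and the subscript $x$ means that all spins other than $S_x$ are held fixed.

One expects the dynamics to be fast whenever correlations decay exponentially. For the Ising model this is known up to the critical point, by monotonicity \cite{MO94,MOS94} or by the correlation inequality of Ding, Song and Sun \cite{DSS23,BD24}. For the Potts model the random-cluster representation gives access to the uniqueness regime; see \cite{Ale98} for the plane and the recent work \cite{BGPZ26}. For the XY model the question has, as far as we know, remained open. The available results require a mixing hypothesis such as Dobrushin's condition \cite{SZ92}, or the spectral high-temperature condition of Bauerschmidt and Bodineau \cite{BB19}. The difficulty is that the circle has no order and there are no extremal boundary conditions. Even for the static model, the classical correlation inequalities give uniqueness only among translation-invariant Gibbs measures \cite{BFL77,MMP78}.

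Our first result settles the question in the plane.

\begin{theorem}\label{thm:plane}
Let $d=2$ and $\beta<\beta_c$. There is $K=K(\beta)$ such that $\mu_\Lambda^\tau$ satisfies AT of entropy with multiplier $K$ for every rectangle $\Lambda$ and every boundary condition $\tau$. Consequently the Glauber dynamics mixes in $O(N\log N)$ steps, where $N=|\Lambda|$, and the Langevin dynamics satisfies a log-Sobolev inequality uniformly in $\Lambda$ and $\tau$. For $\beta\ge\beta_c$ no such $K$ exists.
\end{theorem}

In higher dimensions we obtain a subpolynomial multiplier with periodic boundary conditions.

\begin{theorem}\label{thm:torus}
Let $d\ge2$, $\beta<\beta_c$ and $\kappa=1/(d^2-d+1)$. The XY model on the torus $(\Z/n\Z)^d$ with $N=n^d$ sites satisfies AT of variance with multiplier $\exp(O((\log N)^{1-\kappa}))$. Consequently the Glauber dynamics mixes in at most $N^{2+o(1)}$ steps.
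\end{theorem}

We do not obtain a constant multiplier for $d\ge3$, and we prove no upper bound on the mixing time for $\beta\ge\beta_c$. The static estimate behind our results is weak spatial mixing under arbitrary boundary conditions.

\begin{theorem}\label{thm:wsm}
Let $d\ge2$ and $\beta<\beta_c$. There are $C,c>0$ such that for all finite $W\subseteq\Lambda\subset\Z^d$ and all boundary conditions $\tau,\tau'$, the marginals on $W$ satisfy
\[
\dtv\big(\mu_\Lambda^\tau|_W,\ \mu_\Lambda^{\tau'}|_W\big)\le C\sum_{x\in W}e^{-c\,\dist(x,\Lambda^c)}.
\]
In particular there is exactly one infinite-volume Gibbs measure.
\end{theorem}

Our approach builds on the separator method of Chen \cite{Che23}. There, cutting a system along a separator costs a factor exponential in the size of the separator, or a factor close to one if spatial mixing is available, and the cuts are repeated recursively. A surface around a cube of side $r$ has order $r^{d-1}$ sites, which is too many. We therefore measure a separator differently. Each coordinate of the spin has a sign and an amplitude, and the signs form two Ising models with their own random-cluster bonds \cite{Wol89,Cha98}. When the boundary signs are forgotten the system is monotone \cite{Cha98,CC98}. So we charge a surface only for the sites that know a boundary sign, namely those joined to the boundary by bonds. The main new step shows that behind a surface with $w$ such sites there is, with high probability, another with $O(w/r)$ of them. After $d$ rounds we reach a separator of cost one, and monotonicity takes over.

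In the plane we then cut rectangles along columns. That weak mixing suffices for this in two dimensions is a phenomenon discovered in \cite{MOS94} for finite spin spaces. On the torus we first show that a monotone chain on amplitudes and bonds relaxes quickly, adapting a recursion of Martinelli and Olivieri \cite{MO94} (see also \cite{HS22}). We then implement its moves by single-site updates. The regions involved have polylogarithmic volume, and recursive balanced separators reduce their cost to $N^{o(1)}$.

\paragraph{Paper organization.}
Section~\ref{sec:pre} sets up the tools. Theorem~\ref{thm:wsm} is proved in Section~\ref{sec:wsm}, Theorem~\ref{thm:plane} in Section~\ref{sec:plane}, and Theorem~\ref{thm:torus} in Section~\ref{sec:torus}. The lemmas of Section~\ref{sec:pre} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

Distances are in the $\ell^\infty$ norm. We write $B_r(x)$ for the cube of radius $r$ around $x$, and $B_r=B_r(0)$. The constants $C,c>0$ depend only on $\beta$ and $d$ and may change from line to line. We use repeatedly that the conditional law of one spin has density between $e^{-4d\beta}$ and $e^{4d\beta}$.

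\subsection{Decay of the magnetization}

The hypothesis $\beta<\beta_c$ enters only through the following consequence of the Simon--Lieb inequality.

\begin{lemma}\label{lem:decay}
Let $\beta<\beta_c$. Under $\mu_{B_r}^\tau$ with $\tau\equiv(1,0)$, the first coordinate of $S_0$ has mean at most $Ce^{-cr}$. Moreover $\chi(\beta_c)=\infty$.
\end{lemma}

\subsection{Block factorization of variance and entropy}

For a set of sites $A$, the symbols $\E_A$, $\Var_A$ and $\Ent_A$ refer to the conditional law given the spins outside $A$.

\begin{lemma}\label{lem:mixing}
For a system with $N\ge2$ sites, AT of variance with multiplier $K\ge1$ implies mixing time $O(KN^2)$, and AT of entropy implies mixing time $O(KN\log N)$.
\end{lemma}

The next lemma handles a cut across which correlations are weak. It goes back to \cite{Ces01,DPP02}; the form and proof used here are from \cite{Che23}.

\begin{lemma}\label{lem:two-block}
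Let $Y_1,Y_2$ be random variables whose joint law has density in $[1-\eps,1+\eps]$ with respect to the product of its marginals, where $\eps<1/2$. Then every nonnegative $f$ on the same probability space satisfies
\[
\Ent f\le\frac{1-\eps}{1-2\eps}\Big(\E[\Ent(f\mid Y_1)]+\E[\Ent(f\mid Y_2)]\Big).
\]
\end{lemma}

Without any assumption on correlations we can use the recursion of \cite{Che23} over balanced separators.

\begin{lemma}\label{lem:separator}
For every $\beta$, every finite $V\subset\Z^d$ and every $\tau$, the measure $\mu_V^\tau$ satisfies AT of variance and of entropy with multiplier $\exp(C|V|^{(d-1)/d})$.
\end{lemma}

\subsection{Bonds and symmetric boundary conditions}

Assume now that boundary spins are unit vectors. Write $S_x=(s_xa_x,\tilde s_xb_x)$ with signs $s_x,\tilde s_x=\pm1$ and amplitudes $a_x\in[0,1]$, $b_x=(1-a_x^2)^{1/2}$. Given the spins, we independently open bonds of two types on each edge $e=xy$:
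\[
\Pr[\omega_e=1]=\one\{s_x=s_y\}(1-e^{-2\beta a_xa_y}),\qquad
\Pr[\tom_e=1]=\one\{\tilde s_x=\tilde s_y\}(1-e^{-2\beta b_xb_y}).
\]
Let $\nu_\Lambda^\tau$ be the joint law. With $p(u,0)=e^{-\beta u}$ and $p(u,1)=2\sinh(\beta u)$, it is proportional to
\begin{equation}\label{eq:joint}
\prod_{e=xy}p(a_xa_y,\omega_e)\,p(b_xb_y,\tom_e)\prod_x dS_x,
\end{equation}
restricted to $s$ constant on $\omega$-clusters and $\tilde s$ constant on $\tom$-clusters. We write $x\conn A$ if $x$ is joined to $A$ by an open $\omega$-path or by an open $\tom$-path.

We call $X=(a,\omega,\tom)$ the \emph{skeleton}. Given $X$, the clusters that avoid the boundary have independent uniform signs. Skeletons are ordered by
\[
X\le X'\iff a\le a',\quad \omega\le\omega',\quad\tom\ge\tom'.
\]
The function
\[
\phi_x(X)=a_x-b_x+\sum_{e\ni x}(\omega_e-\tom_e)
\]
is increasing. For $X\le X'$, the difference $\phi_x(X')-\phi_x(X)$ is the total absolute change in $a_x$, $b_x$ and the bonds at $x$. Exchanging the two spin coordinates reverses the order and negates $\phi_x$.

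\begin{definition}
A \emph{symmetric boundary condition} $\xi$ on $U$ consists of amplitudes on $\partial U$ and two partitions $\pi,\tilde\pi$ of $\partial U$. The measure $\nu_U^\xi$ is given by \eqref{eq:joint} on $E(U)$, with the boundary signs also summed over, subject to $s$ being constant on the blocks of $\pi$ and $\tilde s$ on those of $\tilde\pi$. We write $\xi\le\xi'$ if $a\le a'$, the partition $\pi'$ is coarser than $\pi$, and $\tilde\pi'$ is finer than $\tilde\pi$. The largest and smallest conditions are denoted $+$ and $-$.
\end{definition}

A constant spin boundary condition gives the same skeleton law as a symmetric one in which each partition is a single block. In particular $\tau\equiv(1,0)$ gives the skeleton law of $\nu_U^+$.

The \emph{exterior} of $U$ consists of the amplitudes outside $U$ and the bonds outside $E(U)$. By \eqref{eq:joint}, conditioning on the exterior produces a measure $\nu_U^\xi$, whose partitions record the exterior connections, provided that no site of $\partial U$ is joined in the exterior to a prescribed spin. This proviso holds automatically on the torus and under symmetric boundary conditions. Conditioning on the outside signs as well produces a measure $\nu_U^\tau$.

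The following monotonicity is essentially due to Chayes \cite{Cha98}; see also \cite{CC98,DF22}.

\begin{lemma}\label{lem:mono}
If $\xi\le\xi'$, then the skeleton under $\nu_U^\xi$ is stochastically dominated by the skeleton under $\nu_U^{\xi'}$.
\end{lemma}

\section{Spatial Mixing via Random Separators}\label{sec:wsm}

From now on $\beta<\beta_c$ unless stated otherwise.

\subsection{Estimates under symmetric boundary conditions}

\begin{lemma}\label{lem:sym}
Let $B_r(x)\subseteq U$ and let $\xi$ be symmetric. Then
\[
\nu_U^\xi\big(x\conn\partial B_r(x)\big)\le Ce^{-cr}\qquad\text{and}\qquad \nu_U^+(\phi_x)\le Ce^{-cr}.
\]
\end{lemma}

\begin{proof}
We condition on the exterior of $B_r(x)$ and use Lemma~\ref{lem:mono}. Together with the exchange of coordinates, this reduces both claims to $U=B_r(x)$ and $\tau\equiv(1,0)$, and the first claim to $\omega$-paths.

Let $F$ be the event that an $\omega$-path joins $x$ to $\partial U$. The mean of $s_xa_x$ equals $\E[a_x\one_F]$. Since $\Pr[a_x<\eps]\le C\eps$, Lemma~\ref{lem:decay} gives $\Pr[F]\le C\eps+Ce^{-cr}/\eps$. Taking $\eps=e^{-cr/2}$ proves the first claim.

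For the second, $\E[\phi_x\mid S]$ is a bounded function of the spins at $x$ and its neighbors. It changes sign when these spins are all reflected in the diagonal. Now express the spins in the basis $(1,1)/\sqrt2$, $(1,-1)/\sqrt2$ and draw new bonds in that basis, so that the reflection negates $\tilde s$. Suppose none of the $2d+1$ sites is joined to $\partial U$ by $\tom$. Flipping their $\tom$-clusters then preserves the measure and negates the function. The boundary condition is still constant, so the first claim bounds the probability of the complementary event by $Ce^{-cr}$.
\end{proof}

\begin{lemma}\label{lem:volume}
There is $c_0>0$ such that the following holds for large $\ell$, all $\ell\le k\le8d\ell$, all symmetric $\xi$ and all $v\ge1$. Under $\nu_{B_k}^\xi$, the probability that at least $v$ sites $x\in B_{k-\ell}$ satisfy $x\conn\partial B_k$ is at most $e^{-c_0v}$.
\end{lemma}

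\begin{proof}
Tile $\Z^d$ by cubes of a constant side $L$, and keep the tiles contained in $B_{k-\ell/2}$. Call a tile bad if it contains a site $y$ with $y\conn\partial B_L(y)$. Given the exterior of its $L$-neighborhood, a tile is bad with probability at most $\eps=CL^de^{-cL}$, by Lemma~\ref{lem:sym}. Any $j$ tiles include $j/C$ whose neighborhoods are pairwise at distance at least two. So $j$ given tiles are all bad with probability at most $\eps^{j/C}$.

Suppose $x\in B_{k-\ell}$ and $x\conn\partial B_k$. Following the path, we see that $x$ lies in a connected component of at least $\ell/(4L)$ bad tiles, where touching tiles count as adjacent. On the event in question, the components of this kind contain $j\ge v/L^d$ tiles in total, and there are at most $4Lj/\ell$ of them. Choosing their sizes, their shapes and one tile in each shows that the number of such families is at most
\[
C^j(2k+1)^{4dLj/\ell}\le(2C)^j
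\]
for large $\ell$, with $C$ independent of $L$. Fix $L$ so that $2C\eps^{1/C}\le1/4$, and sum over $j\ge v/L^d$.
\end{proof}

\subsection{Shrinking the separator}

We now extend the first bound of Lemma~\ref{lem:sym} to all boundary conditions. Prescribed signs destroy monotonicity, and removing all of them at once would cost $\exp(Cr^{d-1})$.

\begin{proposition}\label{prop:arm}
For every boundary condition $\tau$ of unit vectors, $\nu_{B_r}^\tau(0\conn\partial B_r)\le Ce^{-cr}$.
\end{proposition}

\begin{proof}
We may assume that $r$ is large. Set $\ell=\lfloor r/(4d)\rfloor$. For $k\le r$ let $\GG_k$ be generated by the exterior of $B_k$; these $\sigma$-fields grow as $k$ decreases. A site of $\partial B_k$ is \emph{marked} if it is joined to $\partial B_r$ by an $\omega$-path or an $\tom$-path outside $E(B_k)$. Let $w_k$ be the number of marked sites, which is $\GG_k$-measurable. Then $w_r\le Cr^{d-1}$, and $w_k=0$ rules out $0\conn\partial B_r$.

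\emph{The cost of a separator.} Condition on $\GG_k$. Define a symmetric condition $\xi$ on $B_k$ from the exterior amplitudes and connections, except that sites joined to $\partial B_r$ by $\omega$ are made singletons of $\pi$, and likewise for $\tom$ and $\tilde\pi$. By \eqref{eq:joint}, the conditional law inside $B_k$ is $\nu_{B_k}^\xi$ conditioned on the signs of these singletons. There are at most $2w_k$ such signs. A site of $\partial B_k$ has only one neighbor in $B_k$. Hence under $\nu_{B_k}^\xi$ each of these signs takes either value with probability at least $1/(1+e^{2\beta})$, given all the other signs and amplitudes. It follows that every event $F$ for the skeleton in $B_k$ satisfies
\begin{equation}\label{eq:cost}
\Pr[F\mid\GG_k]\le e^{C_0w_k}\,\nu_{B_k}^\xi(F),\qquad C_0=2\log(1+e^{2\beta}).
\end{equation}

\emph{One round.} Let $k\ge2\ell$ and $m=\lfloor 2C_0w_k/(c_0\ell)\rfloor+1$. Suppose that $w_j\ge m$ for all $\ell$ values $k-2\ell\le j<k-\ell$. The sets $\partial B_j$ are disjoint subsets of $B_{k-\ell}$, and each of their marked sites is joined to $\partial B_k$ inside $E(B_k)$. By \eqref{eq:cost} and Lemma~\ref{lem:volume}, this has conditional probability at most
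\[
e^{C_0w_k-c_0m\ell}\le e^{-c_0m\ell/2}\le e^{-c_0\ell/2}.
\]
Otherwise let $j$ be the largest value in this range with $w_j<m$. Then
\[
w_j\le\frac{2C_0}{c_0\ell}\,w_k .
\]
The choice of $j$ is determined by $\GG_j$, so the next round can start from $j$.

Start from $k=r$ and perform $d$ rounds. The radius stays above $r-2d\ell\ge r/2$. With probability at least $1-de^{-c_0\ell/2}$, we end at a surface with at most $Cr^{d-1}(2C_0/(c_0\ell))^d<1$ marked sites.
\end{proof}

By conditioning on the spins outside $B_r(x)$, the same bound holds for $x\conn\partial B_r(x)$ in any domain containing that cube.

\subsection{Proof of Theorem~\ref{thm:wsm}}

Conditioning on the spins adjacent to $\partial\Lambda$ reduces the theorem to boundary conditions of unit vectors. We construct a coupling of $\mu_\Lambda^\tau$ and $\mu_\Lambda^{\tau'}$ such that
\begin{equation}\label{eq:coupling}
\E|S_x-S'_x|\le Ce^{-c\,\dist(x,\Lambda^c)}\qquad\text{for all }x\in\Lambda.
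\end{equation}

Sample the two skeletons $X,X'$ independently. Let $A$ consist of $\partial\Lambda$ and all sites joined to it in either skeleton, and let $U=\{x\in\Lambda:\dist(x,A)\ge2\}$. No edge of $E(U)$ touches $A$. So for each fixed set $U_0$, the event $U=U_0$ is determined by the two exteriors of $U_0$. Given $U$ and the exteriors, both skeletons in $U$ have symmetric boundary conditions, because $\partial U$ is disjoint from $A$.

Resample the two skeletons in $U$, coupling both below one sample of $\nu_U^+$ by Lemma~\ref{lem:mono}. If $B_r(y)\subseteq U$, then the expected total difference between $X$ and $X'$ in $a_y$, $b_y$ and the bonds at $y$ is at most
\begin{equation}\label{eq:local}
2\big(\nu_U^+(\phi_y)-\nu_U^-(\phi_y)\big)=4\nu_U^+(\phi_y)\le Ce^{-cr}.
\end{equation}
Finally, assign the signs. Every cluster that avoids $\partial\Lambda$ and occurs in both skeletons receives the same sign in both.

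Fix $x$ and let $r=\lfloor\dist(x,\Lambda^c)/4\rfloor$, which we may assume is large. By Proposition~\ref{prop:arm} and \eqref{eq:local}, with probability at least $1-Cr^de^{-cr}$ all of the following hold:
\begin{itemize}
\item $B_{2r}(x)\subseteq U$;
\item both clusters of $x$ in $X$ are contained in $B_r(x)$;
\item the bonds of $X$ and $X'$ agree on $E(B_r(x))$.
\end{itemize}
On this event the signs at $x$ agree, so $|S_x-S_x'|\le|a_x-a'_x|+|b_x-b'_x|$. Another use of \eqref{eq:local} gives \eqref{eq:coupling}.

To pass to total variation, resample $W$ in both copies. The two energies on $W$ differ uniformly by at most $2d\beta\sum_{y\in\partial W}|S_y-S'_y|$. The total variation distance between the conditional laws is at most a constant times this sum. Taking expectations proves the bound, which is trivial if $\partial W$ meets $\partial\Lambda$. Letting $\Lambda\uparrow\Z^d$ gives uniqueness, and existence follows from compactness. \qed

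\section{Optimal Mixing in the Plane}\label{sec:plane}

Here $d=2$. Theorem~\ref{thm:wsm} controls all of a column except a bounded number of sites at its two ends. A column therefore behaves like a separator of bounded size.

\subsection{Block factorization for rectangles}

\begin{lemma}\label{lem:column}
There are $\alpha,g_0>0$ with the following property. Let $m\ge2$ and $g=\lceil g_0\log m\rceil$, and consider a rectangle of width $w$ and height at most $2m$. If two boundary conditions differ only along its right side, then the laws of its leftmost column are within total variation distance $(1-\alpha)^{w/g-2}$.
\end{lemma}

\begin{proof}
There is nothing to prove if $w<2g$. Otherwise consider the $g$-th column from the right. Let $W$ be the set of its sites at distance more than $h_0$ from the top and bottom boundaries. By Theorem~\ref{thm:wsm}, the two laws on $W$ are within distance
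\[
2C\sum_{j>h_0}e^{-cj}+2Cme^{-cg}\le\frac12
\]
for suitable constants $h_0$ and $g_0$. Given the spins in $W$, the other at most $2h_0$ spins of the column have joint density at least $e^{-16\beta h_0}$. So the whole column can be coupled to agree with probability at least $\alpha=\frac12e^{-16\beta h_0}$.

If the coupling succeeds, everything to the left of the column can be made to agree. If it fails, we face the same situation in a rectangle of width $w-g$. We get at least $w/g-2$ attempts.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $m$ be large and $w=\lfloor\sqrt m\rfloor$. Let $\Lambda$ be a rectangle of height at most $2m$ with more than $j+w$ columns, where $j\ge1$. Let $A$ consist of its first $j+w$ columns, and $B$ of all but its first $j$ columns. Then under any boundary condition
\[
\Ent f\le(1+3/m)\big(\E[\Ent_Af]+\E[\Ent_Bf]\big).
\]
\end{lemma}

\begin{proof}
Let $Y_1=S_{\Lambda\setminus B}$ and $Y_2=S_{\Lambda\setminus A}$. The conditional law of $Y_2$ given $Y_1$ depends only on column $j$. Change one spin $S_u$ in that column to $S_u'$, and let $v$ be the right neighbor of $u$. This multiplies the conditional density of $Y_2$ by
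\[
\frac{\E[F\mid Y_1,Y_2]}{\E[F\mid Y_1]},\qquad F=e^{\beta(S'_u-S_u)\cdot S_v}\in[e^{-2\beta},e^{2\beta}].
\]
By Lemma~\ref{lem:column} applied to $A\cap B$, this ratio is within $e^{4\beta}(1-\alpha)^{w/g-2}$ of one. For large $m$ the error is at most $m^{-3}$. We change the at most $2m$ spins of the column one at a time. Any two conditional densities of $Y_2$ then have ratio within $1/m$ of one, and Lemma~\ref{lem:two-block} applies with $\eps=1/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plane}}

Let $K(p,h)$ be the best multiplier for AT of entropy that is valid for all rectangles of width at most $p$ and height at most $h$, under all boundary conditions. It is finite by Lemma~\ref{lem:separator}, and it is symmetric in $p$ and $h$.

We average over disjoint overlaps, as in \cite{Ces01,BCC02}. Let $m$ be large, $m'=\lfloor3m/2\rfloor$ and $h\le m'$. Consider a rectangle of height at most $h$ whose width lies in $(m,m']$. Apply Lemma~\ref{lem:rect} with $j=\lceil m/2\rceil+(i-1)w$ for $1\le i\le q=\lfloor\sqrt m/3\rfloor$. All the blocks $A_i,B_i$ have width at most $m$, so the multiplier $K(m,h)$ applies in each. The overlaps $A_i\cap B_i$ are disjoint, so a site lies in at most $q+1$ of the $2q$ blocks. Averaging over $i$ gives
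\[
K(m',h)\le(1+3/m)(1+1/q)\,K(m,h).
\]
Using this in both directions yields $K(m',m')\le(1+Cm^{-1/2})K(m,m)$. The product of these factors converges along the geometrically growing scales, so $\sup_mK(m,m)<\infty$.

The mixing time follows from Lemma~\ref{lem:mixing}. Each one-site conditional law is a bounded perturbation of the uniform law on the circle. Thus $\Ent_x(f^2)\le C\,\E_x|\nabla_xf|^2$ by \cite{HS87}, and summing over $x$ gives the log-Sobolev inequality.

Conversely, suppose that a uniform $K$ exists at some $\beta$. Linearizing around constant functions gives AT of variance with the same multiplier. Apply it to the first coordinate of $\sum_xS_x$ in a square with free boundary condition. This gives $\frac12\sum_{x,y}\E[S_x\cdot S_y]\le KN$. Letting the square grow, we get $\chi(\beta)\le2K$, and so $\beta<\beta_c$ by Lemma~\ref{lem:decay}. \qed

\section{Rapid Mixing on the Torus in Every Dimension}\label{sec:torus}

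We may assume that $n$ is large. All expectations in this section are under the joint law of spins and bonds on the torus.

\subsection{A monotone chain on skeletons}

The \emph{star} of $x$ consists of $a_x$ and the bonds at $x$. Let $X^{-x}$ be the rest of the skeleton.

\begin{lemma}\label{lem:skeleton}
Every square-integrable function $g$ of the skeleton satisfies
\[
\Var g\le(\log N)^{C}\sum_x\E[\Var(g\mid X^{-x})].
\]
\end{lemma}

\begin{proof}
Let $Q_t$ be the reversible chain that resamples each star at rate one. The update at $x$ uses $\nu_{\{x\}}^\xi$, where $\xi$ is induced by $X^{-x}$. We must bound its spectral gap from below. By Lemma~\ref{lem:mono} the chain is monotone. Let $\top$ be the largest skeleton and put $\delta(t)=Q_t\phi_x(\top)$. This does not depend on $x$ and is nonincreasing in $t$. By the exchange of coordinates, $\E\phi_x=0$ and $|Q_t\phi_x|\le\delta(t)$ everywhere.

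\emph{Step 1: a Lipschitz bound.} Give skeletons the $\ell^1$ metric in the variables $a,b,\omega,\tom$, and write $\osc\, g=\sup g-\inf g$. We claim that
\begin{equation}\label{eq:lip}
\Lip(Q_{2t}g)\le C\,\osc(Q_tg)+Ce^{-t}\big(\osc\, g+\Lip(g)\big).
\end{equation}
It suffices to compare two starting points that differ in one bond or in one amplitude. For a bond, the difference is at most $\osc(Q_{2t}g)\le\osc(Q_tg)$.

Suppose instead that they differ only in the amplitudes at $y$, by distance $\rho$. Use the same clocks for both chains. Updates at sites other than $y$ and its neighbors can be made identical. An update at a neighbor can be made identical except with probability $C\rho$, since the energy and the bond probabilities change by $O(\rho)$. If no failure has occurred, the first update at $y$ merges the chains. So the difference is at most
\[
C\rho\int_0^{2t}e^{-u}\,\osc(Q_{2t-u}g)\,du+e^{-2t}\rho\,\Lip(g).
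\]
Splitting the integral at $u=t$ proves \eqref{eq:lip}.

\emph{Step 2: comparison with a cube.} Let $U=B_r(x)$ with $r\le n/4$. Define a chain $Q^U$ in which the exterior of $U$ is frozen at its value in $\top$, and each update resamples only the unfrozen part of the star. This chain preserves the skeleton law of $\nu_U^+$.

The chain $Q^U$ is monotone and dominates $Q$. For an update at $y\in U$ this is Lemma~\ref{lem:mono}. For $y\notin U$, let $Q$ first draw $a_y$ and the bonds at $y$ outside $E(U)$; these cannot exceed the frozen values in the order. The remaining bonds then have random-cluster laws, which are monotone in all other variables \cite{Gri06}.

With probability bounded below, an update at $y\in U$ closes all bonds at $y$ and draws $a_y$ from a fixed law. So $Q^U$ converges to equilibrium at a rate depending only on $r$. By Lemma~\ref{lem:sym}, for every $\eps>0$ there is therefore $t_0$ with $\delta(t_0)\le\eps$ for all large $n$.

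\emph{Step 3: squaring the error.} Couple $X\sim Q_t(\top,\cdot)$ above a stationary skeleton $Y$. Let $Z$ agree with $X$ on the exterior of $U$ and with $Y$ elsewhere. The expected distance between $X$ and $Z$ is at most
\[
\sum_{y\in U}\E[\phi_y(X)-\phi_y(Y)]=|U|\,\delta(t).
\]
The law of $Y$ inside $U$ is dominated by $\nu_U^+$. Hence Step 2 and Lemma~\ref{lem:sym} give $\E[Q_{2t}\phi_x(Z)]\le\nu_U^+(\phi_x)\le Ce^{-cr}$. Set $u(t)=\delta(t)+e^{-t}$. Since $\delta(3t)=\E[Q_{2t}\phi_x(X)]$, the bound \eqref{eq:lip} for $g=\phi_x$ yields
\[
u(3t)\le Ce^{-cr}+Cr^du(t)^2 .
\]
Suppose $u(t)$ lies between $N^{-3}$ and a small constant. We may then take $r=\lceil(2/c)\log(1/u(t))\rceil$, which gives $u(3t)\le u(t)^{3/2}$. Starting from $t_0$, after $O(\log\log N)$ triplings we reach a time $t_1\le(\log N)^C$ with $u(t_1)\le N^{-3}$.

Now let $\Lip(g)\le1$. Coupling any start below $\top$ shows that $\osc(Q_tg)\le4N\delta(t)$. So \eqref{eq:lip} gives $\Lip(Q_{2t_1}g)\le CNu(t_1)\le1/e$. Iterating, $\Var(Q_{2kt_1}g)=O_N(e^{-2k})$ as $k\to\infty$. Lipschitz functions are dense in $L^2$, so by the spectral theorem the gap is at least $1/(2t_1)$.
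\end{proof}

\subsection{Factorization into clusters}

Consider the $\omega$-clusters and $\tom$-clusters of $X^{-x}$ on the torus with $x$ removed. Let $R_x$ be the union of $\{x\}$ and those clusters that contain a neighbor of $x$. Let $\HH_x$ be generated by $X^{-x}$ and the signs of all the other clusters. The set $R_x$ is connected, and $\HH_x$ determines both $R_x$ and all spins outside it.

\begin{lemma}\label{lem:clusters}
Every square-integrable function $f$ of the spins satisfies
\[
\Var f\le(\log N)^C\sum_x\E[\Var(f\mid\HH_x)].
\]
\end{lemma}

\begin{proof}
Write $\Var f=\E[\Var(f\mid X)]+\Var g$ with $g=\E[f\mid X]$. Given $X$, the cluster signs are independent. By the Efron--Stein inequality, the first term is at most the sum, over $x$ and the two bond types, of the expected variance from resampling the sign of the cluster of $x$. Such a resampling fixes everything in $\HH_x$. So the first term is at most $2\sum_x\E[\Var(f\mid\HH_x)]$.

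Given $X^{-x}$, the signs recorded in $\HH_x$ are independent of the star of $x$. Therefore
\[
g-\E[g\mid X^{-x}]=\E\big[f-\E[f\mid\HH_x]\ \big|\ X\big].
\]
By Jensen's inequality, $\E[\Var(g\mid X^{-x})]\le\E[\Var(f\mid\HH_x)]$. Now apply Lemma~\ref{lem:skeleton}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

Assume $\E f=0$. Let $\ell=\lceil(\log N)^\kappa\rceil$ and $M=\lceil A\log N/\ell\rceil$,where $A$ is a large constant. Partition the torus into boxes with sides between $\ell$ and $2\ell$, and call two boxes adjacent if they touch. Let $\Gamma_x$ be the collection of connected families of at most $M$ boxes that include the box of $x$. Then $|\Gamma_x|\le C^M$. For a family $\gamma$, let $V_\gamma$ be the union of its boxes and the adjacent ones. Let $\gamma_x$ be the family of boxes that meet $R_x$.

\emph{Small clusters.} On the event $\gamma_x=\gamma$, the function $\E_{V_\gamma}f$ is determined by $\HH_x$. Hence
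\begin{equation}\label{eq:small}
\E\big[\one\{|\gamma_x|\le M\}\Var(f\mid\HH_x)\big]\le\sum_{\gamma\in\Gamma_x}\E[\Var_{V_\gamma}f].
\end{equation}

\emph{Large clusters.} Call a box bad if it contains a site $y$ with $y\conn\partial B_{\lfloor\ell/2\rfloor}(y)$. For $\gamma\in\Gamma_x$ with $|\gamma|=M$, let $F_\gamma$ be the event that all but at most $3^d$ of its boxes, namely those not equal or adjacent to the box of $x$, are bad. If $|\gamma_x|>M$, then some $F_\gamma$ occurs.

Among the boxes required to be bad, choose $cM$ whose unions with their adjacent boxes are pairwise at distance at least two. Applying Proposition~\ref{prop:arm} in each of these regions in turn gives
\[
\Pr[F_\gamma\mid S_y,\ y\notin V_\gamma]\le(C\ell^de^{-c\ell})^{cM}\le e^{-c_1M\ell},
\]
where $c_1>0$ does not depend on $A$. Since $f^2\le2(\E_{V_\gamma}f)^2+2(f-\E_{V_\gamma}f)^2$, we obtain
\begin{equation}\label{eq:large}
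\E\big[\one\{|\gamma_x|>M\}\Var(f\mid\HH_x)\big]\le\sum_{\gamma\in\Gamma_x,\,|\gamma|=M}\E[f^2\one_{F_\gamma}]
\le2C^Me^{-c_1M\ell}\Var f+2\sum_{\gamma\in\Gamma_x}\E[\Var_{V_\gamma}f].
\end{equation}

Insert \eqref{eq:small} and \eqref{eq:large} into Lemma~\ref{lem:clusters}. The coefficient of $\Var f$ on the right is at most $2(\log N)^CNC^MN^{-c_1A}$. Since $C^M=N^{o(1)}$, this is below $1/2$ for $A=2/c_1$ and large $N$. Thus
\[
\Var f\le6(\log N)^C\sum_x\sum_{\gamma\in\Gamma_x}\E[\Var_{V_\gamma}f].
\]
Each $V_\gamma$ is connected and has at most $CM\ell^d$ sites, so it can be viewed as a subset of $\Z^d$ and Lemma~\ref{lem:separator} applies to it. A given site lies in $V_\gamma$ for at most $C^M\ell^d$ pairs $(x,\gamma)$. We conclude that AT of variance holds with multiplier
\[
(\log N)^C\exp\big(CM+C(M\ell^d)^{(d-1)/d}\big).
\]
By the choice of $\kappa$, both terms in the exponent are $O((\log N)^{1-\kappa})$. Lemma~\ref{lem:mixing} gives the mixing time. \qed

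\section{Proofs of the Preliminary Lemmas}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:decay}}

We use two classical facts about the XY model with nonnegative couplings on a finite graph. By Ginibre's inequality \cite{Gin70}, the correlations $\langle S_x\cdot S_y\rangle$ are nonnegative and increase with the couplings. The Simon--Lieb inequality \cite{Sim80,Lie80,Riv80} says that if an induced subgraph $H$ contains $x$ but not $z$, then
\[
\langle S_x\cdot S_z\rangle\le\sum_{y}\langle S_x\cdot S_y\rangle_H\,\langle S_y\cdot S_z\rangle .
\]
The sum is over the vertices of $H$ with a neighbor outside $H$, and $\langle\cdot\rangle_H$ is the free model on $H$.

If $\chi(\beta)<\infty$, there is $k\ge1$ with $\sum_{|y|=k}\langle S_0\cdot S_y\rangle_{B_k}<1/2$. Contract $\partial B_r$ to a single vertex $z$. By rotation invariance, the mean in the lemma equals $\langle S_0\cdot S_z\rangle$. Applying the inequality $\lfloor r/k\rfloor$ times with translates of $B_k$ bounds it by $2^{-\lfloor r/k\rfloor}$.

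The condition on $k$ persists under a small increase of $\beta$, and the same iteration shows that it forces $G$ to decay exponentially. So $\chi(\beta_c)$ cannot be finite. \qed

\subsection{Proofs of Lemmas~\ref{lem:mixing}, \ref{lem:two-block} and~\ref{lem:separator}}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
After $O(N\log N)$ steps, every site has been updated with probability at least $7/8$. Condition on such a sequence of sites. Each final spin was drawn from a bounded density given the past, so the law has density at most $e^{CN}$ with respect to the Gibbs distribution. This density has variance at most $e^{CN}$ and entropy at most $CN$.

A further step replaces a density $f$ by $\frac1N\sum_x\E_xf$. By convexity, its entropy is at most
\[
\Ent f-\frac1N\sum_x\E[\Ent_xf]\le\Big(1-\frac1{KN}\Big)\Ent f,
\]
and the same holds for variance. The Cauchy--Schwarz and Pinsker inequalities finish the proof.
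\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two-block}]
Normalize $\E f=1$ and let $f_i=\E[f\mid Y_i]$. Using $u\log(u/v)\ge u-v$, we get
\[
\Ent f-\Ent f_1-\Ent f_2=\E\Big[f\log\frac f{f_1f_2}\Big]\ge-\E[(f_1-1)(f_2-1)].
\]
By the hypothesis and Pinsker's inequality, the last expectation is at most
\[
\eps\,\E|f_1-1|\,\E|f_2-1|\le\eps(\Ent f_1+\Ent f_2).
\]
So $\Ent f_1+\Ent f_2\le\Ent f/(1-\eps)$. Now use $\E[\Ent(f\mid Y_i)]=\Ent f-\Ent f_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separator}]
We first find a balanced separator; see \cite{MTTV97} for far more general results. Let $v=|V|$. For each coordinate $i$, let $l_i$ be the least integer such that at least $v/(4d)$ sites have $x_i\le l_i$. Let $u_i$ be the greatest integer such that at least $v/(4d)$ sites have $x_i\ge u_i$. The box $\prod_i[l_i,u_i]$ contains at least $v/2$ sites, so one of its sides contains at least $(v/2)^{1/d}$ integers. Some hyperplane perpendicular to this side and crossing it meets $V$ in a set $T$ of at most $2v^{(d-1)/d}$ sites. The parts $A,B$ on its two sides each have at most $(1-\frac1{4d})v$ sites.

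Deleting the edges at $T$ changes the density by a factor between $e^{-C|T|}$ and $e^{C|T|}$. The resulting measure is a product of uniform spins on $T$ and Gibbs distributions on $A$ and $B$. It satisfies AT with the largest of the multipliers of its factors.

We compare the two measures as in \cite{HS87}. The quantities $\Var f$ and $\E[\Var_xf]$ are infima of $\E(f-g)^2$, over constant $g$ and over $g$ not depending on $S_x$, respectively. For entropy the same holds with the nonnegative integrand $f\log(f/g)-f+g$. So each changes by a factor at most $e^{C|T|}$. The best multiplier $K(v)$ for sets of at most $v$ sites therefore satisfies
\[
K(v)\le e^{Cv^{(d-1)/d}}K\big(\lfloor(1-\tfrac1{4d})v\rfloor\big),\qquad K(0)=K(1)=1,
\]
and the exponents form a geometric series.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mono}}

Summing over signs and bonds shows that the amplitudes in $U$ have density proportional to $Z_\pi(a)Z_{\tilde\pi}(b)$ with respect to a product measure. Here $Z_\pi(a)$ is the partition function of the zero-field Ising model on $E(U)$ with couplings $\beta a_xa_y$ and with the blocks of $\pi$ contracted. For $x\in U$ and $a_x\in(0,1)$,
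\[
\frac{\partial}{\partial a_x}\log\big(Z_\pi(a)Z_{\tilde\pi}(b)\big)
=\beta\sum_{y\sim x}a_y\langle s_xs_y\rangle_{a,\pi}-\beta\,\frac{a_x}{b_x}\sum_{y\sim x}b_y\langle\tilde s_x\tilde s_y\rangle_{b,\tilde\pi}.
\]
By Griffiths' inequalities, the Ising correlations are nonnegative and increase with the couplings and under contraction. For fixed $a_x$, the right side is thus increasing in the other amplitudes $a_y$ and in $\xi$. So the one-site conditional laws are ordered in likelihood ratio. A monotone coupling of the two Gibbs samplers shows that the amplitudes under $\xi$ are dominated by those under $\xi'$.

Given the amplitudes, $\omega$ and $\tom$ are independent random-cluster configurations with cluster weight two. Their edge parameters are $1-e^{-2\beta a_xa_y}$ and $1-e^{-2\beta b_xb_y}$, and their wirings are $\pi$ and $\tilde\pi$. Such measures increase stochastically with the edge parameters and the wiring \cite{Gri06}, so the coupling extends to the bonds. \qed

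\end{document}
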